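\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\newtheorem*{question*}{Question}
\renewcommand{\thesubsection}{\thesection\alph{subsection}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\dimvn}{\dim_{\mathrm{vN}}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Add}{\operatorname{Add}}
\newcommand{\Move}{\operatorname{Move}}

\begin{document}

\title{On the Atiyah problem for finitely presented groups}
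\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the $l^2$-Betti numbers arising from finitely presented residually finite groups: they are exactly the non-negative computable reals. Equivalently, these are the rational homology growth rates of closed manifolds along residual towers of normal covers. Without residual finiteness we realize every non-negative real which can be approximated with quasi-polynomially many changes of mind. This class strictly contains the non-negative differences of left-computable reals. For sofic groups we prove an upper bound of the same kind, which does not match the lower one. The main tools are an embedding of finitely presented residually finite algebras into finitely presented residually finite groups, and a machine which makes adaptive queries to the relations of a group in very little space.
\end{abstract}

\maketitle
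\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The $l^2$-Betti numbers of a normal covering of a closed manifold were defined by M.~Atiyah \cite{At}, who asked whether they can be irrational. The possible values depend only on the deck group $G$ and have an algebraic description. A matrix $T$ over $\Q G$ acts on a finite power of $l^2G$, and its kernel has a von Neumann dimension $\dimvn\ker T$. Such a dimension is called an \textbf{$l^2$-Betti number arising from $G$}, and $\cC(G)$ denotes the set of all of them. Universal coverings correspond to finitely presented groups, and this article is about the following problem, posed by {\L}.~Grabowski in \cite[Question 1]{Gr}.

\begin{question*}
Which real numbers arise from finitely presented groups?
\end{question*}

The existence of irrational $l^2$-Betti numbers is due to T.~Austin \cite{Au}. Grabowski then proved that every non-negative real arises from a finitely generated group, and that every non-negative computable real arises from a finitely presented group \cite[Theorems 1.3 and 1.4]{Gr}. M.~Pichot, T.~Schick and A.~\.Zuk \cite{PSZ} obtained similar results independently. They also realized, over finitely presented groups, certain lacunary series indexed by recursively enumerable sets. In both papers the finite presentations come from Higman's embedding theorem \cite{Hi}, which gives no control over finite quotients. For finitely presented residually finite groups, the irrational values known to us are particular numbers, such as those in \cite[Corollary 1.2]{Gr} and \cite{GS}.

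Upper bounds were studied by T.~Groth and by C.~L\"oh and M.~Uschold (see \cite{LU}). A number arising from a finitely presented group is right-computable relative to the halting problem. The numbers arising from finitely generated groups of determinant class with solvable word problem are exactly the non-negative computable reals.

\subsection{Results}

Our first theorem answers the question for residually finite groups. It strengthens \cite[Theorem 1.4]{Gr} to an equivalence.

\begin{theorem}\label{thm_rf}
A real number is an $l^2$-Betti number arising from a finitely presented residually finite group if and only if it is non-negative and computable.
\end{theorem}

The ``only if'' part is known \cite{LU}, and the realization is new. The theorem has a consequence which does not mention $l^2$-invariants.

\begin{corollary}\label{cor_growth}
A real number $r$ is non-negative and computable if and only if
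$$
r=\lim_{i\to\infty}\frac{b_p(\widetilde W/G_i;\Q)}{[\pi_1W:G_i]}
$$
for some closed connected manifold $W$, some degree $p$, and some descending chain of finite index normal subgroups $G_i$ of $\pi_1W$ with trivial intersection.
\end{corollary}

The same construction strengthens \cite[Theorem 1.3]{Gr}.

\begin{theorem}\label{thm_fg}
Every non-negative real number is an $l^2$-Betti number arising from a finitely generated residually finite group.
\end{theorem}

F.~Fournier-Facio and R.~Sauer \cite{FS} realized every positive real as the third $l^2$-Betti number \emph{of} a finitely generated residually finite group. That is a different invariant, and their groups do not have classifying spaces of finite type.

To go beyond computable numbers we count changes of mind. Let $h$ be a non-negative function on $\N$. We call a real number $r$ \textbf{$h$-approximable} if there is a computable function $f\colon\N\times\N\to\Q$ such that, for every $n$, the sequence $f(n,0),f(n,1),\ldots$ changes its value at most $h(n)$ times, and its final value is within $2^{-n}$ of $r$. Only large $n$ matter here, since finitely many final values can be built into $f$. See \cite{Zh} for hierarchies of this type. For us a \textbf{recursively presented} group is finitely generated and has a recursively enumerable set of defining relations.

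\begin{theorem}\label{thm_lower}
There is a constant $c>0$ such that every non-negative $2^{cn^2}$-approximable real number is an $l^2$-Betti number arising from a recursively presented elementary amenable group, and hence from a finitely presented group.
\end{theorem}

\begin{theorem}\label{thm_upper}
Every $l^2$-Betti number arising from a recursively presented sofic group is $2^{2^{C2^n}}$-approximable for some constant $C$.
\end{theorem}

A real is \textbf{weakly computable} if it is the limit of a computable sequence of rationals $q_s$ with $\sum|q_{s+1}-q_s|<\infty$. These numbers form the field generated by the left-computable reals \cite{AWZ}. They include Chaitin's constant and the series from \cite{PSZ} mentioned above. As relations of a group can be enumerated but not withdrawn, it is natural to guess that they are the answer to the question. They are not.

\begin{corollary}\label{cor_weak}
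\begin{enumerate}
\item Every non-negative weakly computable real arises from a finitely presented group, and so does some real which is not weakly computable.
\item Some non-negative real which is computable from the halting problem arises from no recursively presented sofic group.
\end{enumerate}
\end{corollary}

Part (2) shows that the upper bound for sofic groups noted after \cite[Question 1]{Gr} is not attained.

\subsection{Summary}

Section \ref{sec_machines} expresses the acceptance probability of a machine as a von Neumann dimension. The idea is Grabowski's, and Proposition \ref{prop_machine} is a variant of \cite[Theorem 4.3]{Gr} which needs no halting assumption.

Section \ref{sec_algebras} supplies the substitute for Higman's theorem. We encode a decidable set in a finitely presented residually finite algebra, using the semigroups of O.~Kharlampovich, A.~Myasnikov and M.~Sapir \cite{KMS}. We then embed the algebra in a group. The first finitely presented residually finite groups with arbitrarily hard word problem were built in \cite{KMS}, in a different way. Our method of deducing infinitely many commutation relations from finitely many is familiar from Abels' group \cite{Ab} and from presentations of Steinberg groups \cite{KM}.

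Section \ref{sec_examples} describes two machines. The first reads the algebra. The second makes nested queries whose addresses are too long to be stored, so it repeatedly computes and uncomputes them, in the spirit of \cite{Be,BC}. Section \ref{sec_atiyah} proves the theorems.

\subsection{Open questions}

We do not answer Grabowski's question for arbitrary finitely presented groups. Two things are missing.

\begin{question}
Where, between Theorems \ref{thm_lower} and \ref{thm_upper}, does the set of numbers arising from recursively presented sofic groups lie?
\end{question}

\begin{question}
Is every number arising from a finitely presented group $h$-approximable for some computable $h$?
\end{question}

The proof of Theorem \ref{thm_upper} uses soficity only through the determinant conjecture. A counterexample to that conjecture has recently been announced \cite{OA}, so the argument cannot be expected to cover all groups.

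\subsection{Notation, conventions and a lemma}

We write $\F$ for the field with two elements. Algebras are associative unital $\F$-algebras. An algebra is \textbf{residually finite} if its ideals of finite index intersect in $0$. The characteristic function of a set $Y$ is $\chi(Y)$. Matrices over $\Q G$ may be rectangular, since $\ker T=\ker T^*T$. For a class $\cG$ of groups, $\cC(\cG)$ is the union of the sets $\cC(G)$, $G\in\cG$.

\begin{lemma}\label{lem_closure}
If $H$ is a subgroup of $G$ then $\cC(H)\subset\cC(G)$. If a class $\cG$ contains the finite groups and is closed under finite direct products, then $\cC(\cG)$ is closed under addition and under multiplication by non-negative rationals.
\end{lemma}

\begin{proof}
This is contained in \cite[Lemmas 6.1--6.3]{Gr}. They give the first claim, the inclusion $\cC(G)+\cC(G')\subset\cC(G\times G')$, and the equality $\cC(G\times H)=|H|^{-1}\cC(G)$ for finite $H$.
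\end{proof}

\section{Machines}\label{sec_machines}

\subsection{Definitions}

Let $\Gamma$ be a countable group and $V$ a countable left $\F\Gamma$-module. Let $X=\Hom(V,\F)$, with its Haar probability measure $\mu$. The group $\Gamma$ acts on $X$ from the right by $(x\gamma)(v)=x(\gamma v)$. If $v_1,\ldots,v_k\in V$ are linearly independent, then $x(v_1),\ldots,x(v_k)$ are independent unbiased bits.

A \textbf{machine} over $(V,\Gamma)$ consists of a finite set $Q$ of states with two distinct elements $q_0,q_1$, a finite set $D\subset V$, and a partial function
$$
\delta\colon (Q\setminus\{q_1\})\times\F^D\to Q\times\Gamma .
$$
If $\delta(q,x|_D)=(q',\gamma)$, the machine passes from $(q,x)$ to $(q',x\gamma)$, and we say that it \textbf{moves} by $\gamma$. If $\delta$ is undefined, it stops. After moves $\gamma_1,\ldots,\gamma_k$ its \textbf{position} is $\gamma=\gamma_1\cdots\gamma_k$. There it can read the bits $x(\gamma v)$, $v\in D$, of the initial point $x$.

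A point $x$ is \textbf{accepted} if the run from $(q_0,x)$ reaches the state $q_1$. The machine is \textbf{tidy} if for every accepted $x$ this run ends at $(q_1,x)$.

A machine over $(V_1\oplus V_2,\Gamma_1\times\Gamma_2)$ works on $X_1\times X_2$ and has a position in each factor. We speak of separate \textbf{heads}.

\subsection{Expressing the acceptance probability as a von Neumann dimension}

\begin{proposition}\label{prop_machine}
If $Y$ is the set of points accepted by a tidy machine over $(V,\Gamma)$, then $1-\mu(Y)\in\cC(V\rtimes\Gamma)$.
\end{proposition}

\begin{proof}
Put $G=V\rtimes\Gamma$. Identify the von Neumann algebra of $V$ with $L^\infty(X,\mu)$ by sending $v$ to $x\mapsto(-1)^{x(v)}$. Then $\gamma^{-1}\chi(Z)\gamma=\chi(Z\gamma)$ for measurable $Z\subset X$. For $\varepsilon\in\F^D$, the characteristic function $p_\varepsilon$ of $\{x:x|_D=\varepsilon\}$ lies in the rational group ring of $V$.

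Let $N$ be the $Q\times Q$ matrix over $\Q G$ whose $(q',q)$ entry is the sum of $\gamma^{-1}p_\varepsilon$ over all $\varepsilon,\gamma$ with $\delta(q,\varepsilon)=(q',\gamma)$. Let $Y_{k,\gamma}$ be the set of points accepted after exactly $k$ steps at position $\gamma$. These sets partition $Y$, and multiplying out gives
$$
(N^k)_{q_1q_0}=\sum_\gamma\gamma^{-1}\chi(Y_{k,\gamma}).
$$
By tidiness $Y_{k,\gamma}\gamma=Y_{k,\gamma}$. Hence the initial and final projections of the partial isometry $\gamma^{-1}\chi(Y_{k,\gamma})$ both equal $\chi(Y_{k,\gamma})$.

Choose a rational $\theta>0$ with $\theta\|N\|<1$, and let $\Phi$ be the $(q_1,q_0)$ entry of $(1-\theta N)^{-1}=\sum\theta^kN^k$. Then
$$
\Phi^*\Phi=\sum_{k,\gamma}\theta^{2k}\chi(Y_{k,\gamma}),
$$
so $\dimvn\ker\Phi=1-\mu(Y)$.

The equations $\xi_{q_1}=0$ and $((1-\theta N)\xi)_q=0$, for $q\ne q_0$, define the kernel of a matrix over $\Q G$ acting on $\xi\in(l^2G)^Q$. The map $\xi\mapsto((1-\theta N)\xi)_{q_0}$ is an equivariant bounded isomorphism from this kernel onto $\ker\Phi$.
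\end{proof}

\section{Residually finite algebras and groups}\label{sec_algebras}

\subsection{An algebra associated to a set of natural numbers}

A \textbf{counter program} has counters numbered $1,\ldots,m$, with values in $\N=\{0,1,\ldots\}$, and finitely many states. Two states $q_+,q_-$ are final. Every other state $q$ carries one instruction, of one of two forms:
\begin{itemize}
\item increase counter $i$ and go to $q'$;
\item if counter $i$ is positive, decrease it and go to $q'$; otherwise go to $q''$.
\end{itemize}
The next lemma is well known (compare \cite{Da,KMS}).

\begin{lemma}\label{lem_halting}
Let $\Sigma\subset\N$ be decidable. There is a counter program which reaches a final state from every configuration, and which, started in a state $q_0$ with counters $(n,0,\ldots,0)$, ends in $q_+$ if and only if $n\in\Sigma$.
\end{lemma}

\begin{proof}
Fix a Turing machine deciding $\Sigma$. Its status after $b$ steps on input $n$ (accepted, rejected, or still running) is a primitive recursive function of $(n,b)$. By \cite{MR} this function is computed by a program built from increments by concatenation and by loops of the form ``while counter $i$ is positive, decrease it and do $B$'', where $B$ does not involve counter $i$. By induction on the nesting depth, such a program terminates from any instruction and any counter values.

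We may assume that, when run from its beginning, this subroutine clears its auxiliary counters and leaves $n$ and $b$ unchanged. After it, go to $q_+$ or $q_-$ if the Turing machine has accepted or rejected. Otherwise increase $b$ and restart the subroutine. From any configuration the resulting program either ends or arrives at the beginning of the subroutine with some values $n,b$. In the second case it ends once $b$ is large enough.
\end{proof}

\begin{proposition}\label{prop_algebra}
For every $\Sigma\subset\N$ there are a finitely generated residually finite algebra $R$ and elements $s,a,e\in R$ such that $sa^ne=0$ if and only if $n\in\Sigma$. If $\Sigma$ is decidable, then $R$ can be taken finitely presented.
\end{proposition}

\begin{proof}
For general $\Sigma$ take $R=\F\langle s,a,e\rangle/(sa^ne:n\in\Sigma)$. None of the words $sa^ne$ is a subword of another, and truncation by degree shows residual finiteness.

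Let $\Sigma$ be decidable, and take the program from Lemma \ref{lem_halting}. Define a monoid with zero $\mathcal S$. Its generators are the states, $a_0,\ldots,a_m$, and $e_1,\ldots,e_m$. Its relations are the following.
\begin{enumerate}
\item Letters $a_i$, $e_i$ commute with all letters $a_j$, $e_j$ for $j\ne i$.
\item $e_ia_i=e_ie_i=0$, and $bq=0$ for every generator $b$ and every state $q$.
\item $q=q'a_ia_0$ for an instruction of the first form. For an instruction of the second form, $qa_i=q'a_0$ and $qe_i=q''e_ia_0$.
\item $q_+=0$.
\end{enumerate}
Modulo (1) and (2), the non-zero elements have the normal forms
$$
u\,a_0^{n_0}\prod_{i=1}^m a_i^{n_i}e_i^{\varepsilon_i},\qquad \varepsilon_i\in\{0,1\},
$$
where $u$ is a state or is empty. Call those with a state \emph{configurations}.

Multiply a relation (3) by words on the left and on the right. Modulo (1) and (2), either both sides vanish, or the left multiplier is empty and both sides are configurations. In the latter case the right side is obtained from the left by performing one step of the program on $(q,n_1,\ldots,n_m)$ and increasing $n_0$ by one. All steps occur in this way, except that a test of a counter with $n_i=\varepsilon_i=0$ is blocked.

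So we have a directed graph on the configurations in which every vertex has at most one successor and every forward path terminates. Each connected component therefore has a unique terminal vertex, to which all its vertices lead. The value of $n_0$ at that vertex bounds the lengths of these paths, so each component is finite.

The non-zero elements of $\mathcal S$ are the normal forms without a state, together with the components whose terminal state is not $q_+$. Each of them is represented by finitely many words, and so has finitely many divisors.

Let $R$ be the algebra with the same presentation. The non-zero elements of $\mathcal S$ form a basis of $R$. Given $0\ne w\in R$, the basis elements which divide no element of the support of $w$ span an ideal of finite index not containing $w$. Thus $R$ is residually finite. Finally, put $s=q_0$, $a=a_1$ and $e=e_1\cdots e_m$. The run from $sa^ne$ is never blocked, so $sa^ne=0$ exactly when $n\in\Sigma$.
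\end{proof}

\subsection{Embedding an algebra in a group}

\begin{proposition}\label{prop_embedding}
Let $P$ be a finitely generated free group. Let $\pi\colon\F P\to A$ be a surjection onto a residually finite algebra, whose kernel is finitely generated as a two-sided ideal. Let $P$ act on the additive group of $A$ by left multiplication. Then $A\rtimes P$ embeds in a finitely presented residually finite group.
\end{proposition}

\begin{proof}
Choose finite sets $S_1,\ldots,S_l\subset P$ such that the sums $\sum_{g\in S_i}g$ generate $\ker\pi$. The group $H$ is generated by $P^3$ and three letters $\alpha,\beta,\zeta$. For $g\in P$, let $\alpha_g$ and $\zeta_g$ be the conjugates of $\alpha$ and $\zeta$ by $(g,1,1)$, and let $\beta_g$ be the conjugate of $\beta$ by $(1,g,1)$. The relations are those of $P^3$ together with:
\begin{enumerate}
\item $\alpha$, $\beta$, $\zeta$ commute respectively with all elements $(p,p,p')$, $(p',p,p)$, $(p,p',p)$;
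\item $\zeta=[\alpha,\beta]$ and $[\zeta,\alpha]=[\zeta,\beta]=\zeta^2=1$;
\item $\prod_{g\in S_i}\zeta_g=1$ for $i=1,\ldots,l$, the product being taken in some fixed order.
\end{enumerate}
The three subgroups in (1) are finitely generated, so $H$ is finitely presented.

By (1), conjugation by $(p_1,p_2,p_3)$ acts as
\begin{equation}\label{eq_conj}
\alpha_g\mapsto\alpha_{p_1gp_2^{-1}},\qquad
\beta_g\mapsto\beta_{p_2gp_3^{-1}},\qquad
\zeta_g\mapsto\zeta_{p_1gp_3^{-1}}.
\end{equation}
Conjugating the first three relations in (2) by $(gg',g',1)$, $(g,g'^{-1}g,1)$ and $(g,g',1)$ respectively, we get
$$
\zeta_{gg'}=[\alpha_g,\beta_{g'}],\qquad [\zeta_g,\alpha_{g'}]=1,\qquad[\zeta_g,\beta_{g'}]=1
$$
for all $g,g'\in P$. Hence the elements $\zeta_g$ commute with each other and generate a normal elementary abelian $2$-subgroup $Z$. By (3) and \eqref{eq_conj}, the additive surjection $\F P\to Z$, $g\mapsto\zeta_g$, factors through $A$.

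There is a homomorphism $\rho\colon H\to\GL_3(A)$ which sends $(p_1,p_2,p_3)$ to the diagonal matrix with entries $\pi(p_i)$, and sends $\alpha,\beta,\zeta$ to $1+E_{12}$, $1+E_{23}$, $1+E_{13}$. Indeed, these matrices satisfy (1)--(3). We have $\rho(\zeta_g)=1+\pi(g)E_{13}$. Therefore $A\to Z$ is an isomorphism and $\rho$ is injective on $Z$. Since $H$ retracts onto $P^3$, the subgroup generated by $Z$ and $P\times1\times1$ is $A\rtimes P$.

It follows also that $H$ embeds in $\GL_3(A)\times H/Z$. The first factor is residually finite because $A$ is. From the presentation,
$$
H/Z=(F_\alpha\times F_\beta)\rtimes P^3,
$$
where $F_\alpha$ and $F_\beta$ are free on the $\alpha_g$ and on the $\beta_g$, and the action is \eqref{eq_conj}. For a finite quotient $\bar P$ of $P$, the group $H/Z$ maps onto the analogous group built from $\bar P$. That group is virtually a product of two finitely generated free groups, so it is residually finite. A non-trivial element of $H/Z$ involves only finitely many elements of $P$. It survives in any such quotient for which $P\to\bar P$ is injective on these elements together with the identity. Thus $H/Z$ is residually finite, and so is $H$.
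\end{proof}

Taking $P=\Z$ and $A=\F P$, we recover the known fact that the lamplighter group $\Z/2\wr\Z$ embeds in a finitely presented residually finite group.

\section{Machines -- examples}\label{sec_examples}

\subsection{A read-only machine}

\begin{proposition}\label{prop_readonly}
There is an integer $k\ge1$ such that for every $\Sigma\subset\N$ the number
$$
1-\sum_{n\in\N\setminus\Sigma}2^{-k(n+2)-1}
$$
arises from a finitely generated residually finite group. If $\Sigma$ is decidable, it arises from a finitely presented residually finite group.
\end{proposition}

\begin{proof}
\emph{The group.} Take $R,s,a,e$ from Proposition \ref{prop_algebra}, and put $A=M_2(R)$. This algebra is residually finite. Let $B$ be a finite generating set of $R$ containing $1$, $s$ and $a$. Let $P$ be free on letters $g_b$, $b\in B$, and one more letter $g_*$. Define $\pi\colon\F P\to A$ by
$$
\pi(g_b)=1+bE_{12},\qquad\pi(g_*)=1+E_{21}.
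$$
The image contains all matrix units and all $bE_{12}$, so $\pi$ is onto. If $R$ is finitely presented then so is $A$, and then $\ker\pi$ is a finitely generated ideal.

For $t=g_ag_*$ we have
$$
\pi(t)=\begin{pmatrix}1+a&a\\1&1\end{pmatrix},\qquad
\pi(t^{-1})=\begin{pmatrix}1&a\\1&1+a\end{pmatrix},\qquad
\pi(t+t^{-1})=\begin{pmatrix}a&0\\0&a\end{pmatrix}.
$$
Let $m=eE_{22}$, and let $M=\F P\cdot m\subset A$. The element
\begin{equation}\label{eq_wn}
w_n=(g_s+1)(t+t^{-1})^nm=\sum_{j=0}^n\binom nj\big(g_st^{n-2j}m+t^{n-2j}m\big)
\end{equation}
of $M$ equals $sa^neE_{12}$. It vanishes exactly when $n\in\Sigma$.

We use the group $G=(\Z/2\wr\Z)^k\times(M\rtimes P)$, with $k$ chosen below. It is finitely generated. It is residually finite, because $A\rtimes P$ embeds in $\GL_2(A)\times P$ through the affine action on $A$. If $\Sigma$ is decidable, Proposition \ref{prop_embedding} embeds each factor of $G$ in a finitely presented residually finite group.

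\emph{The machine.} A point consists of $k$ tapes in $\F^\Z$ and an element $x\in\Hom(M,\F)$. The machine first checks that, for some $n\ge0$, all $k$ tapes show the word $1\,0^n1$ in cells $0,\ldots,n+1$. If they do not, it stops or runs forever without accepting.

If they do, the position of each tape head serves as a counter with values in $\{0,\ldots,n\}$. Both extreme values are recognized by reading the current cell and the next one. With a fixed number of such counters one can copy, subtract, and halve with remainder. By Lucas' theorem, $\binom nj$ is odd exactly when the binary expansions of $j$ and $n-j$ have no digit $1$ in the same place. So a fixed number of counters suffices to run through $j=0,\ldots,n$ and find the parity of each $\binom nj$. This determines $k$, independently of $\Sigma$.

The head in $P$ moves to $t^n$, visits the positions $t^{n-2j}$ in turn, reading the bit given by $m$, and returns to the identity. It then moves by $g_s$, does the same, and moves by $g_s^{-1}$. By \eqref{eq_wn} the machine can accumulate $x(w_n)$ in its state. It returns all heads to their initial positions, and accepts if $x(w_n)=1$.

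This machine is tidy. The tape condition for a given $n$ has probability $2^{-k(n+2)}$, and these conditions are mutually exclusive. Independently, $x(w_n)=1$ has probability $\frac12$ if $n\notin\Sigma$ and $0$ otherwise. Now apply Proposition \ref{prop_machine} and Lemma \ref{lem_closure}.
\end{proof}

\subsection{A machine with nested queries}\label{sub_nested}

In the previous example, adding relations can change the contribution of a given $n$ only once. We now build a machine for which it can change $2^{n^2}$ times, while the contribution itself is only exponentially small.

\medskip\noindent\emph{The work tape.}
Let $E=\F^\ell$, with $\ell$ chosen below. The group $\Gamma_1=\GL(E)\wr\Z$ acts on $X_1=E^\Z$, which is the dual of $V_1=(E^*)^{\oplus\Z}$. A machine can read the current cell and shift the tape. Since $\GL(E)$ is transitive on $E\setminus\{0\}$, it can also replace a non-zero symbol by any other one. As in \cite{Gr}, it can therefore simulate a Turing machine whose alphabet is contained in $E\setminus\{0\}$.

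Fix two end markers and a blank symbol. For $n\ge1$, let $Z_n\subset X_1$ be the set of tapes whose cells $0,\ldots,n+1$ contain $n$ blanks between the two markers. These sets are disjoint, and $\mu(Z_n)=2^{-\ell(n+2)}$.

\medskip\noindent\emph{The oracle.}
Let $P_0=(\Z/2\wr\Z^2)\times\Z^3$, and let $z_{j,v}$, $(j,v)\in\Z^2$, be the commuting involutions generating the base of the wreath product. Let $P=\Z/2\wr P_0$, and let $b$ be the lamp at the identity. The involutions $g^{-1}bg$, $g\in P_0$, form a basis of the base of $P$.

Given $S\subset P_0$, let $H_S=\langle g^{-1}bg:g\in S\rangle$. Let $M=\F[P/H_S]$, and let $m\in M$ be the trivial coset. For $g\in P_0$ put
$$
r_g=bgm+gm .
$$
Then $r_g=0$ if and only if $g\in S$. The non-zero $r_g$ are linearly independent, since $r_g$ is supported on cosets which project to $g\in P_0$.

Let $V_2=M^{\oplus\Z}$ and $\Gamma_2=P\wr\Z$. A point of $X_2$ is a sequence $(x_j)$ of independent random elements of $\Hom(M,\F)$. For each $j$ the machine has a head with a position $p_j\in P$, and the shift in $\Gamma_2$ selects the active head. The active head can read $x_j(p_jm)$, and can multiply $p_j$ on the right by a generator of $P$.

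The full group is
$$
G_S=\big((E^*\rtimes\GL(E))\wr\Z\big)\times\big((M\rtimes P)\wr\Z\big).
$$
It is finitely generated and elementary amenable. The group $M\rtimes P$ is obtained from $P$ by adding an involution $m$ which commutes with its $P$-conjugates and with $g^{-1}bg$ for all $g\in S$. Hence $G_S$ is recursively presented whenever $S$ is recursively enumerable.

\medskip\noindent\emph{The output bit.}
Fix $n\ge1$ and put $K=2^n$. For $1\le j\le n+1$, vectors $u_1,\ldots,u_{j-1}\in\F^K$, and $1\le v\le K$, define the \textbf{address}
$$
g_n(u_1,\ldots,u_{j-1};v)=\Big(\prod_{i<j}\prod_{w=1}^K z_{i,w}^{\,u_i(w)},\ (n,j,v)\Big)\in P_0 .
$$
Different data give different addresses. Given $(x_j)\in X_2$, define recursively vectors $u_1,\ldots,u_n\in\F^K$ and a bit $o_n$ by
\begin{equation}\label{eq_answers}
u_j(v)=x_j\big(r_{g_n(u_1,\ldots,u_{j-1};v)}\big),\qquad
o_n=x_{n+1}\big(r_{g_n(u_1,\ldots,u_n;1)}\big).
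\end{equation}

\begin{lemma}\label{lem_space}
There is $\ell\ge1$, independent of $S$, and a tidy machine which accepts exactly the points whose work tape lies in some $Z_n$ and for which $o_n=1$.
\end{lemma}

\begin{proof}
The machine first checks that the work tape lies in some $Z_n$. It cannot store the vectors $u_j$, and will record them in the positions of its heads.

For $1\le j<j'\le n+1$ we define a procedure $\Add(j,j')$. It is to be called when heads $1,\ldots,j$ are at the identity. Its net effect is to move head $j'$ by $\prod_vz_{j,v}^{u_j(v)}$ and to leave all other heads where they were. Let $\Move(j)$ stand for the sequence of calls $\Add(1,j),\ldots,\Add(j-1,j)$, which is empty for $j=1$. The procedure $\Add(j,j')$ performs the following block twice.
\begin{enumerate}
\item Do $\Move(j)$.
\item For $v=1,\ldots,K$: move head $j$ by $(1,(n,j,v))$, read its bit, and move it back; if the bit was $1$, move head $j'$ by $z_{j,v}$.
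\item Do $\Move(j)$.
\item Move head $j$ by $b$.
\end{enumerate}

We check correctness by induction on $j$. Heads $1,\ldots,j-1$ are at the identity whenever $\Move(j)$ starts. So $\Move(j)$ moves head $j$ by $\prod_{i<j}\prod_wz_{i,w}^{u_i(w)}$, and step (3) undoes step (1). Write $g=g_n(u_1,\ldots,u_{j-1};v)$. For each $v$, the first pass reads $x_j(gm)$ and the second pass reads $x_j(bgm)$. The sum of these two bits is $u_j(v)$. As the $z_{j,v}$ are commuting involutions, head $j'$ is moved as required. Head $j$ ends at $b^2=1$.

To compute $o_n$, perform the block twice with $j=n+1$. In step (2) use only $v=1$, and add up the two bits in the finite state instead of moving another head. Afterwards all heads are at the identity.

It remains to bound the space. At any moment the active calls have the form $\Add(j_1,n+1),\Add(j_2,j_1),\ldots$, with $n\ge j_1>j_2>\cdots$. We record them by marking the cells $j_1,j_2,\ldots$, and we write in each marked cell the current pass and step of that call. The progress of an unfinished $\Move$ is given by the next marked cell. Step (2) contains no calls, so only the innermost call needs a counter for $v$. A move by $z_{j,v}$ or by $(1,(n,j,v))$ is spelled out in the generators with the help of a fixed number of binary counters bounded by $2^n$. The index of the active head is at most $n+1$.

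Altogether $O(n)$ bits are used. With a fixed number of tracks they fit into cells $1,\ldots,n$, and this determines $\ell$. At the end the machine restores the blanks, returns the work tape and the head selector to their initial positions, and accepts if $o_n=1$.
\end{proof}

\subsection{Properties of the machine with nested queries}

Fix $n$. The \textbf{type} of $u\in\F^K$ is the least $v$ with $u(v)=1$, and is $\infty$ if $u=0$. We write $\operatorname{ty}(u)$ for it, and we order sequences of equal length lexicographically. For $\mathbf i=(i_1,\ldots,i_n)\in\{1,\ldots,K\}^n$ and $\sigma\in\{0,1\}$, let $S_n(\mathbf i,\sigma)$ consist of the following addresses:
\begin{itemize}
\item all $g_n(u_1,\ldots,u_{j-1};v)$ with $j\le n$ and
$$(\operatorname{ty}(u_1),\ldots,\operatorname{ty}(u_{j-1}),v)<(i_1,\ldots,i_j);$$
\item all $g_n(u_1,\ldots,u_n;1)$ such that $(\operatorname{ty}(u_1),\ldots,\operatorname{ty}(u_n))$ is smaller than $\mathbf i$, or is equal to $\mathbf i$ and $\sigma=1$.
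\end{itemize}
These finite sets increase as $(\mathbf i,\sigma)$ increases lexicographically.

\begin{lemma}\label{lem_probability}
Suppose that the addresses $g_n(\cdots)$ lying in $S$ are exactly those in $S_n(\mathbf i,\sigma)$. Then $o_n=1$ with probability $\frac12-\sigma2^{-n-1}$.
\end{lemma}

\begin{proof}
The $x_j$ are independent, and the non-zero $r_g$ are linearly independent. So, given $u_1,\ldots,u_{j-1}$, the vector $u_j$ is uniformly distributed among the vectors which vanish at each $v$ whose address is in $S$.

If $u_1,\ldots,u_{j-1}$ have types $i_1,\ldots,i_{j-1}$, these $v$ are exactly $1,\ldots,i_j-1$. Then $u_j$ has type $i_j$ with probability $\frac12$, and a larger type otherwise. Consequently the sequence of types equals $\mathbf i$ with probability $2^{-n}$, and is larger than $\mathbf i$ otherwise.

The last address in \eqref{eq_answers} thus lies in $S$ with probability $\sigma2^{-n}$. When it does, $o_n=0$. When it does not, $o_n$ is an unbiased bit.
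\end{proof}

Put $L=\ell+1$, and
$$
\omega_n=2^{-2\ell-1}\,2^{-Ln}\quad(n\ge0),\qquad
\lambda=1-\sum_{n\ge1}2^{-\ell(n+2)-1}.
$$
The number $\lambda$ is rational and positive.

\begin{proposition}\label{prop_switches}
Let $\sigma(n,s)\in\{0,1\}$ be a computable function. Suppose that for each $n\ge1$ it changes its value at most $2^{n^2}$ times as $s$ grows, and let $\sigma_n$ be the final value. Then $\lambda+\sum_{n\ge1}\sigma_n\omega_n$ arises from a recursively presented elementary amenable group.
\end{proposition}

\begin{proof}
For each $n$, list the $2K^n=2^{n^2+1}$ pairs $(\mathbf i,\sigma)$ in increasing order. Along this list $\sigma$ alternates, starting with $0$. Keep a pointer into the list, initially at the first pair. At stage $s$, advance the pointer by one if its $\sigma$ differs from $\sigma(n,s)$. There are at most $2^{n^2}+1\le2^{n^2+1}-1$ advances, so the pointer never leaves the list.

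Let $S$ be the union, over all $n$, of the sets $S_n(\mathbf i,\sigma)$ visited by the pointers. This set is recursively enumerable. By monotonicity, its part belonging to $n$ is $S_n(\mathbf i,\sigma_n)$ for some $\mathbf i$. By Lemmas \ref{lem_space} and \ref{lem_probability} and Proposition \ref{prop_machine}, the set $\cC(G_S)$ contains
$$
1-\sum_{n\ge1}2^{-\ell(n+2)}\Big(\frac12-\sigma_n2^{-n-1}\Big)=\lambda+\sum_{n\ge1}\sigma_n\omega_n.\qedhere
$$
\end{proof}

\section{Atiyah problem}\label{sec_atiyah}

\subsection{The upper bound}

We use the following theorem of G.~Elek and E.~Szab\'o \cite{ES}. If $G$ is sofic, $U\in M_k(\Z G)$, and $\nu$ is the spectral measure of $U^*U$, then
\begin{equation}\label{eq_det}
\int_{(0,\infty)}\log t\;d\nu(t)\ge0 .
\end{equation}
The estimate below is the usual one (see \cite{Gr,LU}). We add a count of the words involved.

\begin{proof}[Proof of Theorem \ref{thm_upper}]
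Let $r=\dimvn\ker U$. After clearing denominators we may assume $U\in M_k(\Z G)$. Put $T=U^*U$, and choose an integer $B\ge\max(2,\|T\|)$. The measure $\nu$ has total mass $k$. So \eqref{eq_det} gives $\nu((0,\varepsilon))\le k\log B/\log(1/\varepsilon)$ for $0<\varepsilon<1$.

Let $r_d$ be the von Neumann trace of $(1-T/B)^d$. Then
$$
0\le r_d-r\le\frac{k\log B}{\log(1/\varepsilon)}+ke^{-\varepsilon d/B}.
$$
Take $\varepsilon=B^{-k2^{n+1}}$ and $d=d(n)=B\varepsilon^{-1}(n+1+k)$. Both terms on the right are at most $2^{-n-1}$, and $d(n)\le2^{C'2^n}$ for some constant $C'$.

Lift $T$ to a matrix over the group ring of the free group on the generators of $G$. The sum of the diagonal entries of $(1-T/B)^{d}$ then becomes a computable rational combination of at most $2^{O(d)}$ words. The number $r_d$ is the sum of the coefficients of those words which are trivial in $G$.

The trivial words can be enumerated. Let $f(n,s)$ be the sum of the coefficients, for $d=d(n)$, of the words enumerated within $s$ steps. It changes at most $2^{O(d(n))}$ times, and its final value is $r_{d(n)}$.
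\end{proof}

If the word problem of $G$ is solvable, then $r_{d(n)}$ can be computed from $n$, and so $r$ is computable. Finitely presented residually finite groups are sofic and have solvable word problem. This gives the ``only if'' part of Theorem \ref{thm_rf}.

\subsection{Residually finite groups}

\begin{proof}[Proof of Theorems \ref{thm_rf} and \ref{thm_fg}]
Let $r>0$, the case $r=0$ being trivial. Take $k$ from Proposition \ref{prop_readonly}, and put $\kappa=\sum_{i=0}^{k-1}2^{-i}$. Choose a rational $\rho>0$ such that $y=\kappa-r/\rho$ lies in $(0,2^{-2k})$. Write $y=\sum_{p>2k}y_p2^{-p}$ in binary, and put
$$
\Sigma_i=\{n\in\N:y_{k(n+2)+1+i}=0\},\qquad 0\le i<k .
$$
Then
$$
r=\rho(\kappa-y)=\rho\sum_{i=0}^{k-1}2^{-i}\Big(1-\sum_{n\notin\Sigma_i}2^{-k(n+2)-1}\Big).
$$
By Proposition \ref{prop_readonly} and Lemma \ref{lem_closure}, $r$ arises from a finitely generated residually finite group. If $r$ is computable, then so is $y$, and the sets $\Sigma_i$ are decidable. The same two results then show that $r$ arises from a finitely presented residually finite group.
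\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_growth}]
By L\"uck's approximation theorem \cite{L1}, the limit in the statement equals the $p$-th $l^2$-Betti number of $\widetilde W$. This is the kernel dimension of a combinatorial Laplacian over the finitely presented residually finite group $\pi_1W$, so it is computable.

Conversely, for a finitely presented group $G$ and $r\in\cC(G)$, there is a closed manifold with fundamental group $G$ whose universal covering has third $l^2$-Betti number $r$ (see \cite[Lemma 10.5]{L2} and \cite[Section 1]{PSZ}). Take $G$ from Theorem \ref{thm_rf}, and any chain in $G$ as in the statement.
\end{proof}

\subsection{Finitely presented groups}

\begin{proof}[Proof of Theorem \ref{thm_lower}]
Let $\cG$ be the class of recursively presented elementary amenable groups. Put $c=1/(2L^2)$ and $J=3\cdot2^L$.

Suppose that digits $d_n\in\{0,\ldots,J\}$, $n\ge1$, are the final values of a computable approximation which changes at most $2^{n^2}$ times for each $n$. For $i=1,\ldots,J$, apply Proposition \ref{prop_switches} to the bits recording whether $d_n\ge i$. Adding the results and using Lemma \ref{lem_closure}, we get
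\begin{equation}\label{eq_digits}
J\lambda+\sum_{n\ge1}d_n\omega_n\in\cC(\cG).
\end{equation}

Now let $r>0$ be $h$-approximable, where $h(n)=2^{cn^2}$. Choose a rational $\rho>0$ such that $y=r/\rho-J\lambda$ lies in $(\omega_0,3\omega_0)$. For a suitable integer constant $C$, an approximation of $r$ within $2^{-Ln-C}$ yields an approximation of $y/\omega_n$ within $\frac12$. Round it to the nearest integer and subtract $2$. This gives integers $p_n$, $n\ge1$, with
$$
1\le y/\omega_n-p_n\le3 ,
$$
and $p_n$ has a computable approximation with at most $h(Ln+C)$ changes. The displayed inequality also holds for $p_0=0$.

For $n\ge1$ put
$$
d_n=p_n-2^Lp_{n-1}=2^L(y/\omega_{n-1}-p_{n-1})-(y/\omega_n-p_n).
$$
Then $0\le2^L-3\le d_n\le J$. Since $2^L\omega_n=\omega_{n-1}$, the series $\sum d_n\omega_n$ telescopes, and its sum is $\lim p_n\omega_n=y$.

The induced approximation of $d_n$ changes at most $2h(Ln+C)$ times. By the choice of $c$, this is at most $2^{n^2}$ for large $n$. For the finitely many remaining $n$ we use the final value from the start. So \eqref{eq_digits} applies, and $r=\rho(J\lambda+y)$ belongs to $\cC(\cG)$ by Lemma \ref{lem_closure}.

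Finally, every recursively presented group embeds in a finitely presented group \cite{Hi}, so $r$ also arises from a finitely presented group.
\end{proof}

Corollary \ref{cor_weak} needs a standard diagonalization (compare \cite{Zh}).

\begin{lemma}\label{lem_diagonal}
Let $h\colon\N\to\N$ be computable, and put $h^*(n)=\sum_{i=1}^n(h(2i+2)+1)$. There is a non-negative real which is $h^*$-approximable but not $h$-approximable.
\end{lemma}

\begin{proof}
Let $f_1,f_2,\ldots$ be an effective list of all partial computable functions $\N\times\N\to\Q$. Follow the sequence $f_i(2i+2,0),f_i(2i+2,1),\ldots$ as long as it is defined and has changed at most $h(2i+2)$ times. Let $v_i$ be the last value seen, or $0$ if there is none. Then $v_i$ has a computable approximation with at most $h(2i+2)+1$ changes.

We define $r=\sum_{i\ge1}\sigma_i4^{-i}$, with $\sigma_i\in\{0,1\}$, by induction. Once $\sigma_1,\ldots,\sigma_{i-1}$ are fixed, the two choices of $\sigma_i$ confine $r$ to two intervals at distance $\frac23\,4^{-i}$ from each other. Choose the interval farther from $v_i$, taking $\sigma_i=0$ in case of a tie. Then $|r-v_i|\ge\frac13\,4^{-i}>2^{-2i-2}$, so $f_i$ does not witness that $r$ is $h$-approximable.

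The $n$-th partial sum is within $2^{-n}$ of $r$ and is a computable function of $v_1,\ldots,v_n$. Hence $r$ is $h^*$-approximable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_weak}]
(1) Let $r=\lim q_s$, where $(q_s)$ is computable and has finite total variation $\Lambda$. Start with $f(n,0)=q_0$, and replace the current value by $q_s$ whenever the two differ by more than $2^{-n}$. There are at most $\Lambda2^n$ changes, and the final value is within $2^{-n}$ of $r$. Thus every weakly computable real is $4^n$-approximable.

Lemma \ref{lem_diagonal} with $h(n)=4^n$ gives a non-negative real which is $2^{O(n)}$-approximable and not weakly computable. Theorem \ref{thm_lower} applies to this real and to all non-negative weakly computable reals.

(2) Apply Lemma \ref{lem_diagonal} with $h(n)=2^{2^{4^n}}$. The resulting real is $h^*$-approximable, so it is computable from the halting problem. It is not $2^{2^{C2^n}}$-approximable for any $C$, so Theorem \ref{thm_upper} excludes it.
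\end{proof}

\begin{thebibliography}{KMS}

\bibitem[Ab]{Ab} H.~Abels, \emph{An example of a finitely presented solvable group}, in: Homological Group Theory, London Math. Soc. Lecture Note Ser. 36, 1979.

\bibitem[AWZ]{AWZ} K.~Ambos-Spies, K.~Weihrauch and X.~Zheng, \emph{Weakly computable real numbers}, J. Complexity 16 (2000), 676--690.

\bibitem[At]{At} M.~Atiyah, \emph{Elliptic operators, discrete groups and von Neumann algebras}, Ast\'erisque 32--33 (1976).

\bibitem[Au]{Au} T.~Austin, \emph{Rational group ring elements with kernels having irrational dimension}, Proc. London Math. Soc. 107 (2013).

\bibitem[Be]{Be} C.~Bennett, \emph{Logical reversibility of computation}, IBM J. Res. Develop. 17 (1973).

\bibitem[BC]{BC} M.~Ben-Or and R.~Cleve, \emph{Computing algebraic formulas using a constant number of registers}, SIAM J. Comput. 21 (1992).

\bibitem[Da]{Da} M.~Davis, \emph{A note on universal Turing machines}, in: Automata Studies, Princeton, 1956.

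\bibitem[ES]{ES} G.~Elek and E.~Szab\'o, \emph{Hyperlinearity, essentially free actions and $L^2$-invariants. The sofic property}, Math. Ann. 332 (2005).

\bibitem[FS]{FS} F.~Fournier-Facio and R.~Sauer, \emph{Kazhdan groups of dimension 16 with prescribed second $\ell^2$-Betti number}, arXiv:2601.00074.

\bibitem[Gr]{Gr} {\L}.~Grabowski, \emph{On Turing dynamical systems and the Atiyah problem}, arXiv:1004.2030.

\bibitem[GS]{GS} {\L}.~Grabowski and T.~Schick, \emph{On computing homology gradients over finite fields}, arXiv:1410.1693.

\bibitem[Hi]{Hi} G.~Higman, \emph{Subgroups of finitely presented groups}, Proc. Roy. Soc. London Ser. A 262 (1961).

\bibitem[KMS]{KMS} O.~Kharlampovich, A.~Myasnikov and M.~Sapir, \emph{Algorithmically complex residually finite groups}, arXiv:1204.6506.

\bibitem[KM]{KM} S.~Krsti\'c and J.~McCool, \emph{Presenting $GL_n(k\langle T\rangle)$}, J. Pure Appl. Algebra 141 (1999).

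\bibitem[LU]{LU} C.~L\"oh and M.~Uschold, \emph{$L^2$-Betti numbers and computability of reals}, arXiv:2202.03159.

\bibitem[L1]{L1} W.~L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. 4 (1994).

\bibitem[L2]{L2} W.~L\"uck, \emph{$L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory}, Springer, 2002.

\bibitem[MR]{MR} A.~Meyer and D.~Ritchie, \emph{The complexity of loop programs}, Proc. 22nd ACM National Conference, 1967.

\bibitem[OA]{OA} OpenAI, \emph{A counterexample to the group-ring determinant conjecture}, preprint, 2026, github.com/openai/math.

\bibitem[PSZ]{PSZ} M.~Pichot, T.~Schick and A.~\.Zuk, \emph{Closed manifolds with transcendental $L^2$-Betti numbers}, arXiv:1005.1147.

\bibitem[Zh]{Zh} X.~Zheng, \emph{On the hierarchies of $\Delta^0_2$-real numbers}, RAIRO Theor. Inform. Appl. 41 (2007), 3--25.

\end{thebibliography}

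\end{document}
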